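\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{examples}{Examples}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\tM}{\tilde{\M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Ball}{\mathcal{B}}
\newcommand{\Rq}{\mathcal{R}_Q}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\frk}{\mathfrak{k}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\fra}{\mathfrak{a}}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\pl}{\partial}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\inc}{\operatorname{inc}}
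\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\id}{\operatorname{Id}}
\newcommand{\avg}{\operatorname{avg}}
\numberwithin{equation}{section}

\begin{document}

\title{Locally-Euclidean spaces with singularities of one sign:
superrigidity, fixed points and homogenization limits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Surfaces with torsion are limits of locally-Euclidean surfaces whose cone singularities come in pairs of opposite signs. We ask which geometries can be built from flat pieces if all the singularities carry negative curvature. We show that closed quaternionic- and Cayley-hyperbolic manifolds, although negatively curved, are not even homotopy equivalent to nonpositively-curved polyhedra. More generally, a lattice in a semisimple Lie group with property (T) fixes a point whenever it acts isometrically on a piecewise-Euclidean or piecewise-hyperbolic CAT(0) complex, of any dimension. We also obtain a restriction on K\"ahler manifolds, and a curvature condition on the smooth Gromov-Hausdorff limits of such complexes. The proofs rest on a Bochner inequality that requires no estimate on the singular set of a harmonic map. We obtain it by showing that the incompatibility of the pull-back metric is a measure, whose singular part consists of negative disclinations.
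\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

In the geometric theory of defects, a body is a space that is Euclidean away from a singular set. A disclination is a cone singularity. It is positive if its angle is smaller than $2\pi$ and negative if it is larger. An edge-dislocation is a pair of disclinations of opposite signs. Continuum theories replace the singular set by smooth curvature and torsion fields (see Kr\"oner \cite{Kro81}).

Kupferman and Maor \cite{KM16} justified this replacement for dislocations in two dimensions. They showed that every compact oriented surface with a flat metric connection is a limit of locally-Euclidean surfaces with finitely many edge-dislocations (see \cite{EKM20,Mao24} for the constitutive side and for disclinations). Their construction relies on cancellation, since each of its cells contains curvature of both signs. The present paper is about what can be built, in any dimension, when no cancellation is allowed. The spaces in question are the following.

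\begin{definition}
\label{def:complex}
Let $\kappa\in\{0,-1\}$. A $\kappa$-complex is a connected simplicial complex whose simplices are geodesic simplices in the model spaces of curvature $\kappa$, glued isometrically along faces, and endowed with the resulting length metric. We require that it be complete, and that it either be locally finite or have finitely many isometry types of simplices. It is nonpositively curved if it is locally CAT(0). An NPC complex is a $\kappa$-complex, for either value of $\kappa$, which is CAT(0).
\end{definition}

For a polyhedral surface, nonpositive curvature means that all the disclinations are negative. In higher dimensions it is Gromov's link condition, which also constrains the junctions of disclinations \cite[Chapter II.5]{BH99}. Polyhedral cell complexes are covered by subdivision. We do not assume that the complex is a manifold.

A closed surface of nonpositive curvature is a limit of nonpositively-curved $0$-complexes: one triangulates it and replaces each triangle by a Euclidean one with the same sides. A well-known question, recorded in \cite{CDM97}, is whether a closed manifold of nonpositive curvature carries any nonpositively-curved piecewise-Euclidean metric. Charney, Davis and Moussong \cite{CDM97} showed that real-hyperbolic manifolds do. Irreducible locally symmetric spaces of higher rank do not, by the rigidity theorems of Leeb \cite{Lee00} and of Davis, Okun and Zheng \cite{DOZ99}. These obstructions come from flats. To our knowledge, the question has remained open for negative curvature, and in particular for the other symmetric spaces of rank one.

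We answer it by means of a fixed point theorem, which is our main result.

\begin{theorem}
\label{th:main}
Let $G$ be a connected semisimple Lie group with trivial center and no compact factors, none of whose factors is locally isomorphic to $\mathrm{SO}(n,1)$ or $\mathrm{SU}(n,1)$. Let $\Gamma$ be a lattice in $G$. Then every isometric action of $\Gamma$ on an NPC complex has a fixed point.
\end{theorem}

The condition on the factors is equivalent to Kazhdan's property (T). The lattice need not be uniform, the action need not preserve the triangulation, and there is no restriction on the dimension of the complex.

\begin{corollary}
\label{cor:main}
Let $\M$ be a closed quaternionic-hyperbolic manifold of dimension at least $8$, or a closed Cayley-hyperbolic manifold. Every continuous map from $\M$ to a nonpositively-curved $\kappa$-complex is null-homotopic. In particular, $\M$ has negative sectional curvature, but is not homotopy equivalent to any such complex.
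\end{corollary}

For complexes made of hyperbolic simplices, complex-hyperbolic manifolds of complex dimension at least two are excluded as well:

\begin{theorem}
\label{th:kahler}
Let $\M$ be a closed K\"ahler manifold, and let $Y$ be a finite, nonpositively-curved $(-1)$-complex. Then every continuous map $\M\to Y$ induces the zero map on $H^j(Y;\R)$ for all $j\ge3$.
\end{theorem}

The third theorem is local. It restricts the curvature fields that can emerge from a homogenization of negative defects. Our convention is that $R(v,w,v,w)$ has the sign of the sectional curvature.

\begin{theorem}
\label{th:limit}
Let $\N$ be a complete Riemannian manifold which is a pointed Gromov-Hausdorff limit of NPC complexes, of arbitrary dimensions. Then $\N$ has nonpositive complex sectional curvature: $R(Z,W,\bar Z,\bar W)\le0$ for all $p\in\N$ and $Z,W\in T_p\N\otimes\C$.
\end{theorem}

\begin{examples}
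\leavevmode
\begin{enumerate}
\item Uniform lattices in $\mathrm{Sp}(n,1)$, $n\ge2$, act geometrically on a CAT($-1$) manifold. By Theorem~\ref{th:main}, they do not act properly on any NPC complex.
\item A uniform lattice in $\mathrm{SL}_3(\R)$ fixes a point in every NPC complex on which it acts. On the other hand, $\mathrm{SO}(n,1)$ and $\mathrm{SU}(n,1)$ contain lattices that act on a line by nontrivial translations.
\item Perturb the complex-hyperbolic plane near a point, adding to its curvature tensor there a small multiple of that of the unit sphere. The curvature remains negative, but $R(Z,W,\bar Z,\bar W)>0$ for independent vectors of type $(1,0)$. By Theorem~\ref{th:limit}, this manifold is not a limit of NPC complexes.
\end{enumerate}
\end{examples}

The proofs use harmonic maps. For smooth targets, the relevant Bochner formulas are due to Matsushima \cite{Mat62}, Siu \cite{Siu80}, Sampson \cite{Sam86}, Corlette \cite{Cor92}, Mok, Siu and Yeung \cite{MSY93}, and Jost and Yau \cite{JY93}. Gromov and Schoen \cite{GS92} extended the method to Euclidean buildings, by proving that a harmonic map is smooth off a set of codimension two. Their theory was extended to hyperbolic buildings and related complexes in \cite{DMV11,DM16}, and to non-locally-finite buildings in \cite{BDM24}. In all these works, any two adjacent cells of the target lie in a smooth totally geodesic subspace. This fails already at a typical cone point of a surface.

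For general CAT(0) targets, the Eells-Sampson inequality is known \cite{Fre19,ZZZ19}, but it gives no vanishing theorem when the domain has negative Ricci curvature. Other methods yield Theorem~\ref{th:main} for cubical actions \cite{NR97}, and superrigidity for irreducible lattices in products \cite{Mon06}. Farb \cite{Far09} proved fixed point theorems on CAT(0) complexes for many non-uniform lattices and raised the problem for general lattices of higher rank. Fr\k{a}czyk and Lowe \cite{FL24} treat uniform lattices in $\mathrm{SL}_n(\R)$ when the dimension of the complex is small compared with $n$. Finally, Petrunin \cite{Pet03} discovered that a sign condition on cone angles leaves in the limit more than a sign of the sectional curvature. His condition is stronger than that of Theorem~\ref{th:limit}, but it concerns Lipschitz convergence of polyhedral manifolds.

Our approach does not estimate the singular set. We treat the pull-back metric $\h$ of a harmonic map as a strain, and study Kr\"oner's incompatibility tensor $\inc\h$, which is the linearized curvature of $\h$. For any CAT(0) target, we show that $\inc\h$ is a measure, whose singular part has nonpositive sectional curvature. This is in general too weak for the Bochner formulas. However, $\inc\h$ satisfies the Bianchi identity, so by a theorem of De Philippis and Rindler \cite{DR16} its singular part is pointwise a sum of curvature tensors of disclinations. For such sums the sign of the sectional curvature is enough. The polyhedral structure is only needed to compute the absolutely continuous part.

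In Section~\ref{sec:chords} we prove a second-order estimate for harmonic maps, and in Section~\ref{sec:inc} we use it to construct the incompatibility measure. Section~\ref{sec:bochner} contains the Bochner inequality. Theorem~\ref{th:main}, Corollary~\ref{cor:main} and Theorem~\ref{th:kahler} are proved in Section~\ref{sec:fixed}, and Theorem~\ref{th:limit} in Section~\ref{sec:limit}. Two computations of a classical nature are deferred to the appendices.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Chords and arcs of harmonic maps into CAT(0) spaces}
\label{sec:chords}

The goal of this section is Proposition~\ref{prop:second}, which replaces the $W^{2,2}$ estimate for harmonic maps between manifolds. Throughout, $(\M,\g)$ is a smooth $n$-dimensional Riemannian manifold and $(X,d)$ is a complete CAT(0) space. Any four points of $X$ satisfy the quadrilateral inequality,
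\begin{equation}
\label{eq:quad}
d^2(p_1,p_3)+d^2(p_2,p_4)\le d^2(p_1,p_2)+d^2(p_2,p_3)+d^2(p_3,p_4)+d^2(p_4,p_1).
\end{equation}
We use the following facts, due to Korevaar and Schoen \cite[Chapters 1--2]{KS93}, \cite[Chapter 1]{KS97}.
\begin{enumerate}
\item A map $u\in W^{1,2}_{\mathrm{loc}}(\M,X)$ has a pull-back metric $\h_u$, a locally integrable field of nonnegative symmetric forms. If $Z$ is a smooth vector field with flow $\Phi_t$, then $d(u,u\circ\Phi_t)/t\to\h_u(Z,Z)^{1/2}$ locally in measure. The energy $E(u;A)=\int_A\tr\h_u$ is lower semicontinuous under $L^2$ convergence (this holds for any complete metric target). On a ball $\Ball$, the Poincar\'e inequality $\inf_{q\in X}\int_\Ball d^2(u,q)\le C_\Ball E(u;\Ball)$ holds.

\item On a smoothly embedded ball $\Ball\Subset\M$ there is a unique map $u'$ of least energy with the same trace as $u$. Extended by $u$, it is a Sobolev map, which we call the \emph{harmonic replacement} of $u$ in $\Ball$. The function $d(u,u')$ belongs to $W^{1,2}_0(\Ball)$, with Dirichlet integral at most $CE(u;\Ball)$. The map $u'$ is Lipschitz on every compact subset of $\Ball$, with a constant that depends only on the subset, on $\Ball$ and on $E(u;\Ball)$.
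\end{enumerate}
A map is \emph{harmonic} if it minimizes the energy locally. For the rest of this section $u$ is harmonic and $\h=\h_u$. In particular, $\h$ is locally bounded.

The first lemma is from \cite{GS92}, and we recall its proof.

\begin{lemma}
\label{lem:sub}
For every $p\in X$, the function $F=d^2(u,p)$ satisfies $\Delta F\ge2\tr\h$ weakly.
\end{lemma}

\begin{proof}
Let $\vp\ge0$ be a test function with small support, and let $a=1-t\vp$ with $t>0$ small. Let $u_t(x)$ be the point at fraction $a(x)$ of the geodesic from $p$ to $u(x)$. Comparison with a Euclidean triangle gives
\[
d^2(u_t(x),u_t(y))\le a(x)a(y)\,d^2(u(x),u(y))+(a(x)-a(y))\big((aF)(x)-(aF)(y)\big).
\]
Hence $\tr\h_{u_t}\le a^2\tr\h+\nabla a\cdot\nabla(aF)$. By minimality, the term of order $t$ has a nonnegative integral, that is, $-\int\nabla\vp\cdot\nabla F\ge2\int\vp\tr\h$.
\end{proof}

Fix a coordinate chart, and let $U$ be a coordinate ball whose closure lies in the chart. Define
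\[
S(x,y)=\int_0^1\h_{x+t(y-x)}(y-x,y-x)\,dt,
\qquad
\delta(x,y)=S(x,y)-d^2(u(x),u(y)).
\]
For a fixed vector $v$ and almost every $x$, the curve $t\mapsto u(x+tv)$ has speed $\h(v,v)^{1/2}$. Therefore $\delta(x,x+v)\ge0$ for almost every $x$. The defect $\delta$ measures by how much the image of a coordinate segment fails to be a geodesic of constant speed.

\begin{proposition}
\label{prop:mean}
There is a constant $C$ such that for all small $r>0$,
\[
\int_{|v|\le1}\int_U\delta(x,x+rv)\,dx\,dv\le Cr^4.
\]
\end{proposition}

\begin{proof}
Let $\eta\ge0$ be smooth, compactly supported in the chart, and equal to $1$ on $U$. Set $E_\eta=\int\eta\tr\h$. Integrals are taken with respect to the Riemannian volume, and $\avg_\theta$ is the average over unit tangent vectors. We compare the spherical averages of the two terms in $\delta$.

Let $F_x=d^2(u(\cdot),u(x))$ and $A_x(r)=\avg_\theta F_x(\exp_xr\theta)$. By Lemma~\ref{lem:sub}, for almost every $r$,
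\[
\int_{\pl\Ball(x,r)}\pl_rF_x\ge2\int_{\Ball(x,r)}\tr\h .
\]
On $\pl\Ball(x,r)$ we have $|\nabla F_x|\le Cr$, and the area element is $r^{n-1}(1+O(r^2))\,d\theta$. Hence
\[
A_x'(r)\ge\frac{2}{|S^{n-1}|\,r^{n-1}}\int_{\Ball(x,r)}\tr\h-Cr^3 .
\]
Multiply by $\eta(x)$, and integrate over $x$ and $r$. Since $\int_{\Ball(y,r)}\eta=\frac1n|S^{n-1}|r^n(\eta(y)+O(r^2))$, Fubini's theorem gives
\begin{equation}
\label{eq:chord}
\int\eta(x)A_x(r)\ge\frac{r^2}{n}E_\eta-Cr^4 .
\end{equation}

Next, for $r$ of either sign, let
\[
J(r)=r^{-2}\int\eta(x)\avg_\theta S(x,\exp_xr\theta).
\]
Trivialize the unit tangent bundle by an orthonormal frame, and write $\exp_xr\theta=x+rV$, where $V=V(x,\theta,r)$ is smooth. Then $J(r)$ is an average over $t$ and $\theta$ of $\int\eta(x)\h_{x+trV}(V,V)$. The change of variables $y=x+trV$ gives $J(r)=\int\h_{ij}(y)K^{ij}(y,r)\,dy$, with $K$ smooth and compactly supported in $y$. Thus $J$ is smooth near $r=0$. It is even, by the symmetry $\theta\mapsto-\theta$, and $J(0)=E_\eta/n$. Therefore $J(r)=E_\eta/n+O(r^2)$. Subtracting \eqref{eq:chord},
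\[
\int\eta(x)\avg_\theta\delta(x,\exp_xr\theta)\le Cr^4 .
\]
Since $\delta\ge0$, the claim follows by integrating in polar coordinates.
\end{proof}

Proposition~\ref{prop:mean} does not prevent $\delta/r^4$ from concentrating on a null set. To exclude this we use a discrete form of Schur's bow lemma (cf.\ Alexander and Bishop \cite{AB96}).

\begin{lemma}
\label{lem:bow}
Let $p_0,\dots,p_m\in X$, and set
\[
\ell_i=d(p_{i-1},p_i),\qquad
k_i=\big(2\ell_i^2+2\ell_{i+1}^2-d^2(p_{i-1},p_{i+1})\big)^{1/2},\qquad
k=\sum_{i=1}^{m-1}k_i .
\]
Then $|\ell_{i+1}-\ell_i|\le k_i$, and
\[
m\sum_{i=1}^m\ell_i^2-d^2(p_0,p_m)\le100\,m^2k^2 .
\]
\end{lemma}

\begin{proof}
The first claim follows from the triangle inequality. Let $\ell=\max\ell_i$. The second claim is trivial if $k\ge\ell/10$, so assume that $k<\ell/10$. Then $\ell_i\ge0.9\,\ell$ for all $i$. Let $\pi-\tau_i$ be the comparison angle at $p_i$ of the triangle $p_{i-1}p_ip_{i+1}$. By the law of cosines,
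\[
k_i^2=(\ell_{i+1}-\ell_i)^2+4\ell_i\ell_{i+1}\sin^2(\tau_i/2).
\]
Hence $\tau_i\le2k_i/\ell$, and $\tau=\sum\tau_i\le2k/\ell<1/5$.

Let $r_i=d(p_0,p_i)$. Denote by $\alpha_i$ and $\pi-\beta_i$ the comparison angles at $p_i$ of the triangles $p_0p_ip_{i-1}$ and $p_0p_ip_{i+1}$. Plane geometry gives
\begin{equation}
\label{eq:plane}
\alpha_{i+1}\le\beta_i,\qquad r_{i+1}\ge r_i+\ell_{i+1}\cos\beta_i .
\end{equation}
We show by induction that $\beta_i\le\tau_1+\dots+\tau_i$. For $i=1$ this is an equality. Let $i\ge2$. By \eqref{eq:plane} and the induction hypothesis, $r_i\ge r_2\ge\ell$, and it suffices to prove that $\beta_i\le\alpha_i+\tau_i$. We may assume that $\beta_i>\alpha_i$.

Place the two comparison triangles on opposite sides of their common edge $\tilde p_0\tilde p_i$. The resulting quadrilateral has the angle $\pi-(\beta_i-\alpha_i)<\pi$ at $\tilde p_i$. Since $\ell_i,\ell_{i+1}\le r_i$, each of the triangles has an angle at most $\pi/2$ at $\tilde p_0$. The quadrilateral is therefore convex, and its diagonals meet at a point $\tilde z$. Let $z$ be the corresponding point of the geodesic from $p_0$ to $p_i$. By the CAT(0) inequality,
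\[
d(p_{i-1},p_{i+1})\le d(p_{i-1},z)+d(z,p_{i+1})\le|\tilde p_{i-1}-\tilde p_{i+1}| .
\]
This means that $\tau_i\ge\beta_i-\alpha_i$, and completes the induction.

It now follows from \eqref{eq:plane} that $r_m\ge\cos\tau\sum\ell_i$. Consequently,
\[
m\sum\ell_i^2-r_m^2\le\sum_{i<j}(\ell_i-\ell_j)^2+\tau^2m^2\ell^2\le5m^2k^2 .
\qedhere
\]
\end{proof}

\begin{proposition}
\label{prop:second}
\leavevmode
\begin{enumerate}
\item For almost every $v\in\R^n$ there exists a function $b_v\in L^1(U)$ such that for every $r>0$,
\[
\delta(x,x+rv)\le r^4\int_0^1b_v(x+trv)\,dt
\qquad\text{for a.e.\ }x\in U\cap(U-rv).
\]
\item $\h\in W^{1,2}_{\mathrm{loc}}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:mean} on a slightly larger ball. By Fatou's lemma and scaling, for almost every $v$ there is a sequence $r_j\to0$ along which the functions
\[
a_j(x)=r_j^{-2}\,\delta(x-r_jv,x+r_jv)^{1/2}
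\]
are bounded in $L^2(U)$. We may assume that they converge weakly to a function $a$.

Fix $r$, and apply Lemma~\ref{lem:bow} to $p_i=u(x+ir_jv)$, with $m=\lfloor r/r_j\rfloor$. If $y$ is the midpoint of $y_-$ and $y_+$, then $S(y_-,y_+)=2S(y_-,y)+2S(y,y_+)$. It follows that $k_i\le r_j^2a_j(x+ir_jv)$, and so
\[
\Big(m\sum\ell_i^2-d^2(p_0,p_m)\Big)^{1/2}\le10\,r\sum_{i=1}^{m-1}r_j\,a_j(x+ir_jv)
\]
for almost every $x$. The discrete energies of a Lipschitz curve converge to its energy. Hence the left-hand side converges boundedly, for almost every $x$, to $\delta(x,x+rv)^{1/2}$. The right-hand side converges weakly to $10r^2\int_0^1a(x+trv)\,dt$, as is seen by moving the Riemann sum to a continuous test function. By Jensen's inequality, Item~1 holds with $b_v=100a^2$.

For Item~2, let $s_j(x)=d(u(x),u(x+r_jv))/r_j$. These functions converge boundedly to $s=\h(v,v)^{1/2}$. By the first claim of Lemma~\ref{lem:bow}, $|s_j(x)-s_j(x-r_jv)|\le r_ja_j(x)$. Thus $\pl_vs\in L^2(U)$, and $\pl_v\h(v,v)\in L^2(U)$. The expression $\pl_v\h(v,v)$ is a cubic polynomial in $v$, so all of its coefficients are in $L^2(U)$. The same is then true for $\eta\h$, where $\eta\in C_c^\infty(U)$. A product of nonzero polynomials is nonzero, so for every $\xi\in\R^n$ and every complex symmetric form $A$,
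\[
|\xi||A|\le C\max_{|v|=1}|(\xi\cdot v)A(v,v)| .
\]
By Plancherel's theorem, $\eta\h\in W^{1,2}$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The incompatibility measure}
\label{sec:inc}

We now show that the linearized curvature of $\h$ is a measure, and determine the form of its singular part. The target is still an arbitrary complete CAT(0) space.

We regard a $4$-tensor that is antisymmetric in each of its two pairs of indices as a bilinear form on $\Lambda^2$, by $T(e_i\wedge e_j,e_k\wedge e_l)=T_{ijkl}$. The curvature of a single disclination is a multiple of $\omega\otimes\omega$, where $\omega$ is the area form of the transverse plane. This $2$-form is \emph{decomposable}, i.e., of the form $\xi\wedge a$.

In a chart, the incompatibility of $\h$ is the distribution
\[
(\inc\h)_{ijkl}=\tfrac12\big(\pl_j\pl_k\h_{il}+\pl_i\pl_l\h_{jk}-\pl_i\pl_k\h_{jl}-\pl_j\pl_l\h_{ik}\big).
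\]
It has the symmetries of a curvature tensor. For fixed $k,l$ it is an exact $2$-form in the indices $i,j$, hence it satisfies the Bianchi identity
\begin{equation}
\label{eq:bianchi}
\pl_m(\inc\h)_{ijkl}+\pl_i(\inc\h)_{jmkl}+\pl_j(\inc\h)_{mikl}=0 .
\end{equation}

We need the first-order case of \cite[Theorem 1.1]{DR16}.

\begin{theorem}[De Philippis and Rindler]
\label{th:DR}
Let $\mu$ be a vector-valued Radon measure on an open subset of $\R^n$, satisfying $\sum_iA_i\pl_i\mu=0$ for constant matrices $A_i$. Let $|\mu|^s$ be the singular part of $|\mu|$ with respect to the Lebesgue measure. Then for $|\mu|^s$-almost every $x$ there is a vector $\xi\ne0$ such that $\frac{d\mu}{d|\mu|}(x)\in\ker\sum_i\xi_iA_i$.
\end{theorem}

\begin{proposition}
\label{prop:inc}
Let $u:\M\to X$ be harmonic. In every chart, $\mu=\inc\h_u$ is a Radon measure. For $|\mu|^s$-almost every $x$ there are decomposable $2$-forms $\omega_j$ such that
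\[
\frac{d\mu}{d|\mu|}(x)=-\sum_j\omega_j\otimes\omega_j .
\]
\end{proposition}

\begin{proof}
Fix $v,w\in\R^n$ such that Proposition~\ref{prop:second}(1) applies to both $v+w$ and $v-w$. Almost every pair has this property. Consider the parallelogram with vertices $x+\frac r2(\pm v\pm w)$. Let $\Pi_r\h(x)$ be the sum of $S$ over its four sides, minus the sum of $S$ over its two diagonals.

If $\h$ is smooth, then $S(y-z/2,y+z/2)=\h_y(z,z)+\frac1{24}\pl_z^2\h_y(z,z)+O(|z|^6)$. The terms of order $r^2$ in $\Pi_r\h$ cancel. The coefficient of $r^4$ in the sum over the sides is
\[
\tfrac14(\pl_w^2\h_{vv}+\pl_v^2\h_{ww})+\tfrac1{12}(\pl_v^2\h_{vv}+\pl_w^2\h_{ww}),
\]
and in the sum over the diagonals it is
\[
\tfrac1{12}\big(\pl_v^2\h_{vv}+\pl_w^2\h_{ww}+\pl_w^2\h_{vv}+\pl_v^2\h_{ww}+4\pl_v\pl_w\h_{vw}\big).
\]
Therefore,
\begin{equation}
\label{eq:limit}
\lim_{r\to0}r^{-4}\,\Pi_r\h=-\tfrac13\inc\h(v,w,v,w).
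\end{equation}
Since $\Pi_r$ is a convolution operator, \eqref{eq:limit} holds in the sense of distributions for every locally integrable $\h$.

Take now $\h=\h_u$. On the sides we use $S\ge d^2$, and on the diagonals $S=d^2+\delta$. By \eqref{eq:quad} and Proposition~\ref{prop:second},
\[
r^{-4}\,\Pi_r\h(x)\ge-\sum_\pm\int_{-1/2}^{1/2}b_{v\pm w}\big(x+tr(v\pm w)\big)\,dt .
\]
Letting $r\to0$,
\begin{equation}
\label{eq:sec}
\inc\h(v,w,v,w)\le3(b_{v+w}+b_{v-w})\in L^1(U).
\end{equation}
The left-hand side is thus a Radon measure with a nonpositive singular part. A curvature tensor is determined by its values $T(v,w,v,w)$ on a dense set of pairs, so every component of $\inc\h$ is a linear combination of such measures. Hence $\mu$ is a Radon measure. Applying \eqref{eq:sec} to a countable dense set of pairs, we find that $T=\frac{d\mu}{d|\mu|}(x)$ satisfies $T(v,w,v,w)\le0$ for all $v,w$, at $|\mu|^s$-almost every $x$.

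By \eqref{eq:bianchi} and Theorem~\ref{th:DR}, at $|\mu|^s$-almost every $x$ there is also a $\xi\ne0$ such that $\xi\wedge T(\cdot,\cdot,e_k,e_l)=0$ for all $k,l$. View $T$ as a symmetric operator on $\Lambda^2\R^n$. Its range is then contained in $\xi\wedge\R^n$, which consists of decomposable forms. Every nonzero eigenvalue of $T$ is therefore a sectional curvature of $T$, hence negative. The spectral decomposition of $T$ has the required form.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A Bochner inequality for polyhedral targets}
\label{sec:bochner}

This section combines Proposition~\ref{prop:inc} with a computation of the absolutely continuous part of the incompatibility. The outcome is Theorem~\ref{th:bochner}.

For a symmetric $2$-tensor $B$, set $(B\wedge B)_{ijkl}=B_{ik}B_{jl}-B_{il}B_{jk}$. We pair forms on $\Lambda^2T\M$ by $\ip QT=\frac14Q^{ijkl}T_{ijkl}$, which is the trace of the product of the corresponding operators.

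\begin{definition}
A symmetric form $Q$ on $\Lambda^2T\M$ is admissible if it is parallel, and $\ip Q{B\wedge B}\le0$ for every traceless symmetric $2$-tensor $B$.
\end{definition}

If $a,b$ are orthonormal and $B=a\otimes a-b\otimes b$, then $B\wedge B=-(a\wedge b)\otimes(a\wedge b)$. An admissible form thus satisfies
\begin{equation}
\label{eq:dec}
Q(\omega,\omega)\ge0\qquad\text{for every decomposable }\omega .
\end{equation}
In particular, if $\h$ has eigenvalues $\lambda_i\ge0$ and orthonormal eigenvectors $e_i$, then
\begin{equation}
\label{eq:hh}
\ip Q{\h\wedge\h}=\sum_{i<j}\lambda_i\lambda_j\,Q(e_i\wedge e_j,e_i\wedge e_j)\ge0 .
\end{equation}
With $R$ the curvature tensor of $\M$, define
\[
L_Q\h=\tfrac12Q^{ijkl}\nabla_j\nabla_k\h_{il},
\qquad
\Rq\h=\tfrac14Q^{ijkl}R_{ijkm}\h_l^m .
\]
Since $Q$ is parallel, $L_Q\h$ is a double divergence. Its action on a test function $\vp$ is bounded by $C\int|\h||\nabla^2\vp|$.

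The next two propositions are a version of the classical formulas of \cite{Mat62,Sam86,Cor92,MSY93,JY93}. They are proved in Appendices~\ref{app:identity} and \ref{app:holonomy}.

\begin{proposition}
\label{prop:identity}
Let $Q$ be parallel, and let $f$ be a locally Lipschitz, $W^{2,2}_{\mathrm{loc}}$ map from $\M$ to a Riemannian manifold $\N$. Let $B^\alpha$ be the components of $\nabla df$ in an orthonormal frame of $f^*T\N$. Then, as distributions,
\[
L_Q\h_f+\Rq\h_f=\sum_\alpha\ip Q{B^\alpha\wedge B^\alpha}+\ip Q{f^*R^\N}.
\]
\end{proposition}

\begin{proposition}
\label{prop:holonomy}
Let $\frk\subset\Lambda^2T\M=\mathfrak{so}(T\M)$ be a parallel bundle of Lie subalgebras containing the image of the curvature operator. Let $P$ be the orthogonal projection onto $\frk$, and let $m(\frk)$ be the maximum of $|P\omega|^2$ over decomposable unit elements $\omega$.
\begin{enumerate}
\item $Q=m(\frk)\id-P$ is admissible, and $\Rq\h=-\frac12(1-m(\frk))\Ric^{ij}\h_{ij}$.
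\item If $\M$ is locally isometric to the symmetric space of a group $G$ as in Theorem~\ref{th:main}, and $\frk$ is its isotropy algebra, then $m(\frk)<1$.
\end{enumerate}
\end{proposition}

\begin{theorem}
\label{th:bochner}
Let $X$ be a CAT(0) $\kappa$-complex, let $u:\M\to X$ be harmonic, and let $Q$ be admissible. Then, as distributions,
\[
L_Q\h_u+\Rq\h_u\le\kappa\ip Q{\h_u\wedge\h_u}\le0 .
\]
\end{theorem}

\begin{proof}
Write $\h=\h_u$. The second inequality is \eqref{eq:hh}. In a chart, $L_Q\h-\ip Q{\inc\h}$ involves only $\h$ and its first derivatives, which are in $L^2_{\mathrm{loc}}$ by Proposition~\ref{prop:second}. By Proposition~\ref{prop:inc} and \eqref{eq:dec}, $L_Q\h$ is a Radon measure with a nonpositive singular part. It remains to prove the inequality for its density.

Let $x_0\in\M$, and let $\sigma$ be the simplex containing $p=u(x_0)$ in its interior. A small ball around $p$ meets only simplices $\tau\supset\sigma$, and is a cone over the link of $p$ \cite[I.7.16]{BH99}. In each such $\tau$ we use Fermi coordinates $(f,\rho,\vartheta)$ around $\sigma$. Here $f\in\sigma$ is the foot point, $\rho$ is the distance to it, and $\vartheta$ is the normal direction. Near $p$, the simplex $\tau$ is defined by the condition that $\vartheta$ lie in a fixed spherical simplex, and its metric is
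\[
c(\rho)^2\,df^2+d\rho^2+s(\rho)^2\,d\vartheta^2,
\]
where $(c,s)=(1,\rho)$ if $\kappa=0$, and $(c,s)=(\cosh\rho,\sinh\rho)$ if $\kappa=-1$. These coordinates agree on common faces. Thus $f$ and $\rho$ are Lipschitz near $p$. The operations of moving $f$, or of multiplying $\rho$ by a factor close to $1$, with the other coordinates fixed, are well defined and Lipschitz.

Let $U$ be a neighborhood of $x_0$ which $u$ maps into a sufficiently small ball around $p$. From now on, $f,\rho,\vartheta$ denote the compositions of the coordinates with $u|_U$. The set $Z=\{x\in U:\rho(x)=0\}$ consists of the points of $U$ that are mapped into open simplices of dimension $\dim\sigma$. By the Lindel\"of property, $\M$ is covered by countably many sets of this form. It is therefore enough to bound the density almost everywhere on $Z$. It also follows that $u$ meets only countably many open simplices. On the preimage of each of them, $\h$ can be computed almost everywhere within that simplex. Hence
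\begin{equation}
\label{eq:split}
\h=c(\rho)^2\h_f+\h^\perp,\qquad
\h^\perp=d\rho^2+s(\rho)^2d\vartheta^2,
\end{equation}
with $\h^\perp=0$ almost everywhere on $Z$. The analogous formula holds for the variations of $u$ used below.

First we vary $f$. It is a critical point of $\int c(\rho)^2|df|^2$, so its tension field equals $-2\frac{c'(\rho)}{c(\rho)}\,df(\nabla\rho)$. This field is bounded, and vanishes on $Z$. Since $f$ is Lipschitz, elliptic regularity gives $f\in W^{2,2}_{\mathrm{loc}}(U)$, and $\nabla df$ is traceless almost everywhere on $Z$. By Proposition~\ref{prop:identity}, $L_Q\h_f$ is a locally integrable function, and
\begin{equation}
\label{eq:onZ}
L_Q\h_f+\Rq\h_f\le\kappa\ip Q{\h_f\wedge\h_f}\qquad\text{a.e.\ on }Z .
\end{equation}

Next we replace $\rho$ by $(1+t\vp)\rho$, where $\vp\in C_c^\infty(U)$. The vanishing of the first variation reads
\[
\int\nabla\rho\cdot\nabla(\vp\rho)+\vp\rho\big(cc'|df|^2+ss'|d\vartheta|^2\big)=0 .
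\]
Since $c'\ge0$ and $\rho s'\ge s$, we obtain
\begin{equation}
\label{eq:rho}
\Delta\rho^2\ge2\tr\h^\perp\ge0 .
\end{equation}
Let $x$ be a point of density of $Z$. By the mean value inequality,
\[
\sup_{\Ball(x,r)}\rho^2\le C\,\frac{|\Ball(x,2r)\setminus Z|}{|\Ball(x,2r)|}\sup_{\Ball(x,2r)}\rho^2 .
\]
The quotient tends to zero with $r$. Iterating, $\sup_{\Ball(x,r)}\rho=O(r^j)$ for every $j$. Testing \eqref{eq:rho} with a cutoff function and using \eqref{eq:split}, we get
\begin{equation}
\label{eq:flat}
\int_{\Ball(x,r)}|\h-\h_f|=O(r^j)\qquad\text{for every }j .
\end{equation}

The distribution $\nu=L_Q(\h-\h_f)$ is a Radon measure. At almost every $x$, its density is the limit of $\int\vp_r\,d\nu$, where $\vp_r$ is a standard approximate identity at $x$. Since $|\nabla^2\vp_r|\le Cr^{-n-2}$, it follows from \eqref{eq:flat} that this density vanishes almost everywhere on $Z$. As $\h=\h_f$ almost everywhere on $Z$, the claim follows from \eqref{eq:onZ}.
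\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Fixed points of lattices, and K\"ahler manifolds}
\label{sec:fixed}

We first prove Theorem~\ref{th:main}. The existence of an equivariant harmonic map is not known in advance, so we apply Theorem~\ref{th:bochner} to local harmonic replacements. This is possible because $L_Q$ and $\Rq$ are linear in $\h$.

A group of isometries of a complete CAT(0) space has a fixed point if and only if it has bounded orbits \cite[II.2.8]{BH99}. Having bounded orbits passes to finite extensions and to finite products. A lattice has a finite-index subgroup which is a product of irreducible torsion-free lattices. We may therefore assume that $\Gamma$ is irreducible and torsion-free.

Let $\tM$ be the symmetric space of $G$, with a base point $o$, and let $\M=\Gamma\backslash\tM$. Let $\Gamma$ act isometrically on an NPC complex $X$. Fix a finite symmetric generating set $\Sigma\subset\Gamma$, with word length $|\cdot|$, and set
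\[
D(p)=\max_{\gamma\in\Sigma}d(p,\gamma p).
\]
If $u:\tM\to X$ is equivariant, then $\h_u$ descends to $\M$, and we write $E(u)=E(u;\M)$. All the constants below are independent of $p$.

We quote two further results. First, a probability measure on $X$ with a finite first moment has a barycenter. The barycenter is equivariant, lies in the closed convex hull of the support, and satisfies
\begin{equation}
\label{eq:bar}
d(\operatorname{bar}\nu_0,\operatorname{bar}\nu_1)\le\sup_{\operatorname{Lip}\psi\le1}\int\psi\,d(\nu_0-\nu_1)
\end{equation}
(see \cite[Section 6]{Stu03}). Second, $\Gamma$ is \emph{square-integrable}. That is, there is a measurable fundamental domain $F\subset G$ such that the map $\gamma:G\to\Gamma$ defined by $g\in\gamma(g)F$ satisfies
\begin{equation}
\label{eq:L2}
\int_F|\gamma(gc)|^2\,dg<\infty\qquad\text{for every }c\in G .
\end{equation}
For uniform lattices any bounded $F$ will do. For non-uniform lattices this is due to Shalom, see \cite[Section 2]{Sha00a} for higher rank and \cite[Section 3]{Sha00b} for rank one. The square root of the integral in \eqref{eq:L2} is a measurable subadditive function of $c$, hence it is bounded on compact sets.

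\begin{lemma}
\label{lem:initial}
For every $p\in X$ there is an equivariant, locally Lipschitz map $u_0:\tM\to X$ such that $E(u_0)\le C_0D(p)^2$, and $d(u_0,p)\le C_\Omega D(p)$ on every bounded set $\Omega\subset\tM$.
\end{lemma}

\begin{proof}
Integrating \eqref{eq:L2} over $c$ shows that $|\gamma(\cdot)|\in L^2_{\mathrm{loc}}(G)$. Let $\chi\ge0$ be a smooth $G$-invariant function on $\tM\times\tM$, supported on pairs at distance at most $1$, with $\int_G\chi(x,go)\,dg=1$. Let $u_0(x)$ be the barycenter of the image of the measure $\chi(x,go)\,dg$ under $g\mapsto\gamma(g)p$. This map is equivariant. Since $d(\gamma p,p)\le|\gamma|D(p)$, it follows from \eqref{eq:bar} that both $d(u_0(go),p)$ and the local Lipschitz constant of $u_0$ at $go$ are at most
\[
C\,D(p)\int_{\{c\,:\,\operatorname{dist}(co,o)\le2\}}|\gamma(gc)|\,dc .
\]
This gives the second claim. Squaring and integrating over $g\in F$ gives the first.
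\end{proof}

\begin{lemma}
\label{lem:replace}
Let $u$ be equivariant and of finite energy. Let $u'$ be obtained from $u$ by harmonic replacement in all the lifts of an embedded ball $\Ball\subset\M$. Then
\[
\int_\Ball|\h_u-\h_{u'}|\le C\,E(u)^{1/2}\big(E(u)-E(u')\big)^{1/2},
\qquad
\int_\Ball d^2(u,u')\le C_\Ball E(u).
\]
\end{lemma}

\begin{proof}
For a unit vector $\theta$, let $s=\h_u(\theta,\theta)^{1/2}$ and $s'=\h_{u'}(\theta,\theta)^{1/2}$. The distance function of $X$ is convex, so the corresponding quantity for the pointwise midpoint of $u$ and $u'$ is at most $(s+s')/2$. By the minimality of $u'$,
\[
E(u')\le\tfrac12E(u)+\tfrac12E(u')-\frac n4\int_\Ball\avg_\theta(s-s')^2 .
\]
Since $|\h_u-\h_{u'}|\le C\avg_\theta|s^2-s'^2|$, the first estimate follows from the Cauchy-Schwarz inequality. The second is the Poincar\'e inequality in $W^{1,2}_0(\Ball)$.
\end{proof}

\begin{proposition}
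\label{prop:halve}
There is a constant $C$ such that for every $p\in X$ there exists $p'\in X$ satisfying
\[
D(p')\le\tfrac12D(p)\qquad\text{and}\qquad d(p,p')\le C\,D(p).
\]
\end{proposition}

\begin{proof}
We may assume that $E_0=C_0D(p)^2>0$. The Ricci curvature of $\M$ is bounded above by a negative constant. By Proposition~\ref{prop:holonomy} and Theorem~\ref{th:bochner}, there are a parallel form $Q$ and a constant $c_0>0$ such that
\begin{equation}
\label{eq:gap}
L_Q\h_v+c_0\tr\h_v\le0
\end{equation}
for every harmonic map $v$ from an open subset of $\M$ into $X$.

Let $\Omega\subset\tM$ be a ball containing $\Ball(o,1)$ and its translates by $\Sigma$, and let $\M_0$ be the image of $\Omega$ in $\M$. There exist $\vp_1,\vp_2,\ldots\in C_c^\infty(\M;[0,1])$, equal to $1$ on $\M_0$, whose Hessians are uniformly bounded and have pairwise disjoint supports $A_k$. If $\M$ is compact, take $\vp_k=1$. Otherwise, lift to $\tM$ the distance from a point of $\M$ and average it with the kernel $\chi$. This gives a proper function on $\M$ with bounded first and second derivatives, which we compose with translates of a fixed cutoff function.

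Fix an integer $J$ and a number $\eta>0$. Cover the supports of $\vp_1,\dots,\vp_J$ by finitely many embedded balls $\Ball_i$, with a subordinate partition of unity $\psi_i$. Start from the map $u_0$ of Lemma~\ref{lem:initial}. As long as a replacement in one of the balls $\Ball_i$ lowers the energy by more than $\eta E_0$, perform it. After at most $1/\eta$ steps we reach a map $u$ for which no replacement does so.

Let $u^i$ be the replacement of $u$ in $\Ball_i$. Apply \eqref{eq:gap} to $u^i$ with the test function $\psi_i\vp_k$, $k\le J$. By Lemma~\ref{lem:replace}, substituting $\h_u$ for $\h_{u^i}$ causes an error of at most $C_J\sqrt\eta\,E_0$. Summing over $i$,
\[
c_0E(u;\M_0)\le C\,E(u;A_k)+C_J\sqrt\eta\,E_0 ,
\]
where $C$ does not depend on $J$. For some $k\le J$ we have $E(u;A_k)\le E_0/J$. Given $\e>0$, we can thus choose $J$, and then $\eta$, such that $E(u;\M_0)\le\e E_0$.

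By the Poincar\'e inequality, there is a point $p'$ such that $\int_\Omega d^2(u,p')\le C\e E_0$. For $\gamma\in\Sigma$ and $x\in\Ball(o,1)$,
\[
d(p',\gamma p')\le d(p',u(\gamma x))+d(u(x),p').
\]
Averaging over $x$ gives $D(p')\le C\sqrt\e\,D(p)$, and we fix $\e$ such that $C\sqrt\e\le1/2$. The balls $\Ball_i$ and the bound $1/\eta$ on the number of steps are now fixed, independently of $p$. By Lemma~\ref{lem:replace}, $\int_\Omega d^2(u_0,u)\le CE_0$. The bound on $d(p,p')$ follows by averaging $d(p,p')\le d(p,u_0)+d(u_0,u)+d(u,p')$ over $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Iterating Proposition~\ref{prop:halve} produces a Cauchy sequence $p_j$ with $D(p_j)\to0$. Its limit is fixed by $\Gamma$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The universal cover of a nonpositively-curved $\kappa$-complex $Y$ is an NPC complex, and in particular it is contractible. The group $\pi_1(\M)$ is a lattice in $\mathrm{PSp}(n,1)$, $n\ge2$, or in $F_4^{-20}$. Its image in $\pi_1(Y)$ acts freely on this cover and has a fixed point, so it is trivial.
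\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:kahler}]
Since $Y$ is compact and nonpositively curved, every homotopy class of maps $\M\to Y$ contains a Lipschitz harmonic map $u$ (see \cite[Section 4]{GS92} and \cite[Section 2.7]{KS93}). Theorem~\ref{th:bochner} applies to its local lifts, with $\kappa=-1$. In Proposition~\ref{prop:holonomy}, let $\frk$ consist of the skew endomorphisms that commute with the complex structure. A decomposable element belongs to $\frk$ if and only if its plane is a complex line. Hence $m(\frk)=1$, $Q=\id-P$ and $\Rq=0$.

Integrating the Bochner inequality over $\M$, we find that $\ip Q{\h_u\wedge\h_u}=0$ almost everywhere. By \eqref{eq:hh}, any two eigenvectors $e_i,e_j$ of $\h_u$ with positive eigenvalues span a complex line. Thus $\h_u$ has rank at most $2$ almost everywhere.

Take a simplicial embedding $\iota$ of $Y$ into a Euclidean space, and an open neighborhood $V$ that retracts onto $\iota(Y)$. Every class in $H^j(Y;\R)$ is represented by a smooth closed form on $V$. The differential of the Lipschitz map $\iota\circ u$ has rank at most $2$ almost everywhere, so for $j\ge3$ the pull-back of this form vanishes.
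\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Homogenization limits of NPC complexes}
\label{sec:limit}

In this section we prove Theorem~\ref{th:limit}, by showing that the Bochner inequality survives the passage to the limit. Let $X_j$ be NPC complexes converging to $\N$. Then $\N$ is CAT(0). We embed all the spaces isometrically in one complete metric space, such that the balls of any given radius around the base points converge in the Hausdorff distance.

The domain is $\C^2$, and $Q=\id-P$ is the form used in the proof of Theorem~\ref{th:kahler}. It is the projection onto the plane spanned by the real and imaginary parts of $\pl_{z_1}\wedge\pl_{z_2}$.

\begin{proposition}
\label{prop:limit}
Let $f$ be a smooth harmonic map from an open subset of $\C^2$ into $\N$. Then $L_Q\h_f\le0$.
\end{proposition}

\begin{proof}
Let $\Ball\Subset\Ball'\Subset\Ball''$ be concentric balls, compactly contained in the domain. Choose finitely-valued Borel maps $f_j:\Ball''\to X_j$ with $d(f_j,f)\le\e_j\to0$. Let $\chi_j$ be a standard mollifier of radius $\sqrt{\e_j}$. For $x\in\Ball'$, let $u_j(x)\in X_j$ be the barycenter of the image of $\chi_j(x-y)\,dy$ under $f_j$. Then $u_j\to f$ uniformly. If $\psi$ is a $1$-Lipschitz function on the ambient space, then
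\[
\big|\pl_v\big(\chi_j*\psi(f_j)\big)\big|\le\chi_j*|df(v)|+C\sqrt{\e_j}\,|v| .
\]
By \eqref{eq:bar}, $u_j$ is Lipschitz, and $\h_{u_j}\le\h_f+o(1)$ uniformly on $\Ball'$.

Let $v_j$ be the harmonic replacement of $u_j$ in $\Ball$. These maps take values in a bounded set, because projecting onto a ball of $X_j$ does not increase the energy. They are uniformly Lipschitz on compact subsets of $\Ball$. A subsequence therefore converges, locally uniformly in $\Ball$ and in $L^2(\Ball')$, to a map $v:\Ball'\to\N$ which equals $f$ outside $\Ball$. By lower semicontinuity, $E(v;\Ball')\le E(f;\Ball')$. A harmonic map into $\N$ is the unique minimizer with its boundary values, hence $v=f$.

Passing to a further subsequence, $\h_{v_j}$ converges weakly-$*$ in $L^\infty_{\mathrm{loc}}(\Ball)$ to a tensor $\h_\infty$. The energy of curves is lower semicontinuous, so $\h_\infty\ge\h_f$. On the other hand,
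\[
\int_\Ball\tr\h_\infty\le\limsup_{j\to\infty}E(u_j;\Ball)\le\int_\Ball\tr\h_f .
\]
Thus $\h_\infty=\h_f$. By Theorem~\ref{th:bochner}, $L_Q\h_{v_j}\le0$ in $\Ball$, and this inequality passes to the weak limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:limit}]
Let $A:\C^2\to T_p\N$ be the real-linear map whose complexification sends $\pl_{z_1},\pl_{z_2}$ to $Z,W$. Then $\ip Q{A^*R^\N}$ is a positive multiple of $R^\N(Z,W,\bar Z,\bar W)$.

In normal coordinates at $p$, dilated by $1/r$, the rescaled metric differs from the Euclidean one by $O(r^2)$ in every local $C^k$ norm. By the implicit function theorem, for small $r$ there is a harmonic map from the unit ball into this metric which equals $A+O(r^2)$ in $C^{2,\alpha}$. Scaling back, we obtain harmonic maps $f_r:\Ball(0,r)\to\N$ with
\[
f_r(0)\to p,\qquad df_r(0)\to A,\qquad |\nabla df_r(0)|=O(r).
\]
By Propositions~\ref{prop:identity} and \ref{prop:limit}, $\ip Q{f_r^*R^\N}(0)\le Cr^2$. The claim follows as $r\to0$.
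\end{proof}

\begin{remark}
Two questions are not settled here. The first is which complex-hyperbolic manifolds carry a nonpositively-curved piecewise-Euclidean metric; the proof of Theorem~\ref{th:kahler} needs $\kappa<0$. The second is the exact characterization of the limits in Theorem~\ref{th:limit}, which gives only a necessary condition.
\end{remark}

\appendix
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Proposition~\ref{prop:identity}}
\label{app:identity}

We have to show the following:
\begin{quote}
\itshape
If $Q$ is parallel and $f:\M\to\N$ is locally Lipschitz and $W^{2,2}_{\mathrm{loc}}$, then
$L_Q\h_f+\Rq\h_f=\sum_\alpha\ip Q{B^\alpha\wedge B^\alpha}+\ip Q{f^*R^\N}$.
\end{quote}

\begin{proof}
Mollifying in charts, we can approximate $f$ locally in $W^{2,2}$ by smooth maps with uniformly bounded gradients. All the terms then converge as distributions, so we may assume that $f$ is smooth.

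In an orthonormal frame, write $f_i=df(e_i)$ and $f_{ij}=\nabla df(e_i,e_j)$. Since $f_{kl}$ is symmetric in $k,l$,
\[
Q^{ijkl}\nabla_k\ip{f_i}{f_l}=Q^{ijkl}\ip{\nabla_if_k}{f_l}.
\]
Differentiating once more, and using the antisymmetry of $Q$ in $i,j$,
\[
L_Q\h_f=\tfrac12Q^{ijkl}\ip{f_{ik}}{f_{jl}}+\tfrac14Q^{ijkl}\ip{(\nabla_j\nabla_i-\nabla_i\nabla_j)f_k}{f_l}.
\]
The first term is $\sum_\alpha\ip Q{B^\alpha\wedge B^\alpha}$. In our convention $R_{ijkl}=\ip{R(e_i,e_j)e_l}{e_k}$, and the Ricci identity reads
\[
\ip{(\nabla_j\nabla_i-\nabla_i\nabla_j)f_k}{f_l}=(f^*R^\N)_{ijkl}-R_{ijkm}\ip{f_m}{f_l}.
\]
The second term is therefore $\ip Q{f^*R^\N}-\Rq\h_f$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Admissible forms and holonomy}
\label{app:holonomy}

This appendix contains the proof of Proposition~\ref{prop:holonomy}:
\begin{quote}
\itshape
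The form $Q=m(\frk)\id-P$ is admissible, and $\Rq\h=-\frac12(1-m(\frk))\Ric^{ij}\h_{ij}$. For the symmetric spaces of Theorem~\ref{th:main}, $m(\frk)<1$.
\end{quote}

\begin{proof}
Write $m=m(\frk)$ and $V=T_x\M$. We identify $\Lambda^2V$ with the skew matrices, with the inner product $-\frac12\tr(YY')$. For fixed $k,l$, the $2$-form $R_{ijkl}$ belongs to $\frk$, so $\mathcal R_{\id-P}=0$. Also, $\mathcal R_{\id}\h=\frac12\Ric^{ij}\h_{ij}$. Since $Q=(\id-P)-(1-m)\id$, the formula for $\Rq$ follows.

Let $Y_a$ be an orthonormal basis of $\frk$. For a traceless symmetric $B$,
\[
\ip{\id}{B\wedge B}=-\tfrac12|B|^2,
\qquad
\ip P{B\wedge B}=-\tfrac12\sum_a\tr(Y_aBY_aB).
\]
The last sum is the value at $B\in V\otimes V$ of the quadratic form of the operator $\Omega=-\sum_aY_a\otimes Y_a$. Thus $Q$ is admissible if $\Omega\le m$.

Choose a maximal abelian subalgebra of $\frk$ and a system of positive roots, with half-sum $\varrho$. The Casimir operator $-\sum Y_a^2$ acts on an irreducible representation $V_\lambda$ of highest weight $\lambda$ by the scalar $c(\lambda)=\ip\lambda{\lambda+2\varrho}$. Let $V_\lambda,V_\mu$ be components of $V\otimes\C$. On a component $V_\nu$ of $V_\lambda\otimes V_\mu$, the operator $\Omega$ equals $\frac12(c(\nu)-c(\lambda)-c(\mu))$. Since $\lambda+\mu-\nu$ is a sum of positive roots, $c(\nu)\le c(\lambda+\mu)$, and this eigenvalue is at most $\ip\lambda\mu$. A nonzero weight $\lambda$ of $V\otimes\C$ has the form $Y\mapsto\ip Y{e_1\wedge e_2}$, where $e_1,e_2$ is an orthonormal basis of an invariant plane. Hence $|\lambda|^2\le|P(e_1\wedge e_2)|^2\le m$. It follows that $\ip\lambda\mu\le m$, which proves Item~1.

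For Item~2, by compactness, it suffices to show that the isotropy algebra contains no nonzero decomposable element, that is, no matrix of rank two. Such a matrix would belong to a single factor, so we may assume that $G$ is simple.

Suppose first that the rank is one. For $\mathrm{Sp}(n,1)$, the rotation angles of an element of $\frk=\mathfrak{sp}(n)\oplus\mathfrak{sp}(1)$ are $a_i+b$ and $a_i-b$, $1\le i\le n$. If all but one of them vanish and $n\ge2$, then $b=0$, and so they all vanish. For $F_4^{-20}$, the rotation angles of an element of $\frk=\mathfrak{spin}(9)$ are the eight numbers $\frac12(a_1\pm a_2\pm a_3\pm a_4)$. If seven of them vanish, so does the eighth.

Suppose now that the rank is at least two. Let $\frk\oplus\frp$ be the Cartan decomposition, and assume that $Y\in\frk$ generates the rotations of the plane spanned by orthonormal vectors $e_1$ and $e_2=[Y,e_1]$, and vanishes on its orthogonal complement. Let $\fra\subset\frp$ be a maximal abelian subspace containing $e_1$, and let $\fra'=\fra\cap e_1^\perp$. By the invariance of the Killing form, $e_2\perp\fra$. Thus $Y$ commutes with $\fra'$, and by the Jacobi identity so does $e_2$.

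The element $k=\exp(\pi Y)$ reverses $e_1$ and $e_2$ and fixes their orthogonal complement. It preserves $\fra$, so it permutes the spaces
\[
\frp_\beta=\{y\in\frp:\ [H,[H,y]]=\beta(H)^2y\ \text{ for all }H\in\fra\},
\]
where $\beta$ runs over the restricted roots, up to sign. The root system is irreducible and of rank at least two, so some root $\beta$ vanishes neither on $e_1$ nor on $\fra'$. For this root, $k\frp_\beta\ne\frp_\beta$. Take $0\ne y\in\frp_\beta$. The vector $y-ky$ lies in the span of $e_1,e_2$ and is orthogonal to $\fra$, so it is a multiple of $e_2$. Hence $e_2$ has a nonzero component in $\frp_\beta$. Since $e_2$ commutes with $\fra'$, the root $\beta$ vanishes on $\fra'$, which is a contradiction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{thebibliography}{CDM97}

\bibitem[AB96]{AB96} S. B. Alexander and R. L. Bishop, \emph{Comparison theorems for curves of bounded geodesic curvature in metric spaces of curvature bounded above}, Differential Geom. Appl. \textbf{6} (1996), 67--86.

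\bibitem[BDM24]{BDM24} C. Breiner, B. K. Dees and C. Mese, \emph{Harmonic maps into Euclidean buildings and non-Archimedean superrigidity}, preprint, 2024.

\bibitem[BH99]{BH99} M. R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[CDM97]{CDM97} R. Charney, M. Davis and G. Moussong, \emph{Nonpositively curved, piecewise Euclidean structures on hyperbolic manifolds}, Michigan Math. J. \textbf{44} (1997), 201--208.

\bibitem[Cor92]{Cor92} K. Corlette, \emph{Archimedean superrigidity and hyperbolic geometry}, Ann. of Math. \textbf{135} (1992), 165--182.

\bibitem[DM16]{DM16} G. Daskalopoulos and C. Mese, \emph{On the singular set of harmonic maps into DM-complexes}, Mem. Amer. Math. Soc. \textbf{239} (2016).

\bibitem[DMV11]{DMV11} G. Daskalopoulos, C. Mese and A. Vdovina, \emph{Superrigidity of hyperbolic buildings}, Geom. Funct. Anal. \textbf{21} (2011), 905--919.

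\bibitem[DOZ99]{DOZ99} M. W. Davis, B. Okun and F. Zheng, \emph{Piecewise Euclidean structures and Eberlein's rigidity theorem in the singular case}, Geom. Topol. \textbf{3} (1999), 303--330.

\bibitem[DR16]{DR16} G. De Philippis and F. Rindler, \emph{On the structure of $\mathcal A$-free measures and applications}, Ann. of Math. \textbf{184} (2016), 1017--1039.

\bibitem[EKM20]{EKM20} M. Epstein, R. Kupferman and C. Maor, \emph{Limits of distributed dislocations in geometric and constitutive paradigms}, in: Geometric continuum mechanics, Birkh\"auser, 2020; arXiv:1902.02410.

\bibitem[Far09]{Far09} B. Farb, \emph{Group actions and Helly's theorem}, Adv. Math. \textbf{222} (2009), 1574--1588.

\bibitem[FL24]{FL24} M. Fr\k{a}czyk and B. Lowe, \emph{Minimal submanifolds and waists of locally symmetric spaces}, preprint, 2024.

\bibitem[Fre19]{Fre19} B. Freidin, \emph{A Bochner formula for harmonic maps into non-positively curved metric spaces}, Calc. Var. Partial Differential Equations \textbf{58} (2019).

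\bibitem[GS92]{GS92} M. Gromov and R. Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES \textbf{76} (1992), 165--246.

\bibitem[JY93]{JY93} J. Jost and S.-T. Yau, \emph{Harmonic maps and superrigidity}, Proc. Sympos. Pure Math. \textbf{54}, Part 1 (1993), 245--280.

\bibitem[KM16]{KM16} R. Kupferman and C. Maor, \emph{Riemannian surfaces with torsion as homogenization limits of locally-Euclidean surfaces with dislocation-type singularities}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{146} (2016), 741--768; arXiv:1410.2909.

\bibitem[Kr\"o81]{Kro81} E. Kr\"oner, \emph{Continuum theory of defects}, in: Physics of defects (Les Houches, 1980), North-Holland, 1981.

\bibitem[KS93]{KS93} N. J. Korevaar and R. M. Schoen, \emph{Sobolev spaces and harmonic maps for metric space targets}, Comm. Anal. Geom. \textbf{1} (1993), 561--659.

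\bibitem[KS97]{KS97} N. J. Korevaar and R. M. Schoen, \emph{Global existence theorems for harmonic maps to non-locally compact spaces}, Comm. Anal. Geom. \textbf{5} (1997), 333--387.

\bibitem[Lee00]{Lee00} B. Leeb, \emph{A characterization of irreducible symmetric spaces and Euclidean buildings of higher rank by their asymptotic geometry}, Bonner Math. Schriften \textbf{326} (2000).

\bibitem[Mao24]{Mao24} C. Maor, \emph{On material-uniform elastic bodies with disclinations and their homogenization}, arXiv:2412.14319.

\bibitem[Mat62]{Mat62} Y. Matsushima, \emph{On the first Betti number of compact quotient spaces of higher-dimensional symmetric spaces}, Ann. of Math. \textbf{75} (1962), 312--330.

\bibitem[Mon06]{Mon06} N. Monod, \emph{Superrigidity for irreducible lattices and geometric splitting}, J. Amer. Math. Soc. \textbf{19} (2006), 781--814.

\bibitem[MSY93]{MSY93} N. Mok, Y.-T. Siu and S.-K. Yeung, \emph{Geometric superrigidity}, Invent. Math. \textbf{113} (1993), 57--83.

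\bibitem[NR97]{NR97} G. Niblo and L. Reeves, \emph{Groups acting on CAT(0) cube complexes}, Geom. Topol. \textbf{1} (1997), 1--7.

\bibitem[Pet03]{Pet03} A. Petrunin, \emph{Polyhedral approximations of Riemannian manifolds}, Turkish J. Math. \textbf{27} (2003), 173--187.

\bibitem[Sam86]{Sam86} J. H. Sampson, \emph{Applications of harmonic maps to K\"ahler geometry}, Contemp. Math. \textbf{49} (1986), 125--134.

\bibitem[Sha00a]{Sha00a} Y. Shalom, \emph{Rigidity of commensurators and irreducible lattices}, Invent. Math. \textbf{141} (2000), 1--54.

\bibitem[Sha00b]{Sha00b} Y. Shalom, \emph{Rigidity, unitary representations of semisimple groups, and fundamental groups of manifolds with rank one transformation group}, Ann. of Math. \textbf{152} (2000), 113--182.

\bibitem[Siu80]{Siu80} Y.-T. Siu, \emph{The complex-analyticity of harmonic maps and the strong rigidity of compact K\"ahler manifolds}, Ann. of Math. \textbf{112} (1980), 73--111.

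\bibitem[Stu03]{Stu03} K.-T. Sturm, \emph{Probability measures on metric spaces of nonpositive curvature}, Contemp. Math. \textbf{338} (2003), 357--390.

\bibitem[ZZZ19]{ZZZ19} H.-C. Zhang, X. Zhong and X.-P. Zhu, \emph{Quantitative gradient estimates for harmonic maps into singular spaces}, Sci. China Math. \textbf{62} (2019), 2371--2400.

\end{thebibliography}

\end{document}
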